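# Exact Clique Decompositions in Random Hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all $r>k\ge2$, a random $k$-uniform hypergraph conditioned to satisfy the divisibility conditions has, with high probability, a $K_r^{(k)}$-decomposition if and only if each of its edges lies in a clique. This determines the sharp threshold for exact decompositions, and the limiting probability throughout the critical window. We also find the sharp threshold for $G^{(k)}(n,p)$ to have a clique packing that misses $O(n^{k-1})$ edges. For triangles these thresholds have order $\sqrt{\log n/n}$, while the best earlier bound, due to Delcourt, Kelly, and Postle, was $n^{-1/3+o(1)}$. The conjectures of Mahabaduge and Simkin and of Joos and Smith on fractional decompositions follow.

Our main tool is a canonical-path inequality for properties that are preserved by adding cliques. It takes the place of absorbers.

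## 1. Introduction

A *$K_r^{(k)}$-decomposition* of a $k$-uniform hypergraph (*$k$-graph*) $G$ is a partition of its edges into cliques on $r$ vertices. One can exist only if $G$ is *divisible*, meaning that the number of edges containing any set $T$ with $|T|<k$ is a multiple of $\binom{r-|T|}{k-|T|}$. For large complete $k$-graphs this condition is sufficient, by theorems of Kirkman [17] for triangles, Wilson [21] for graphs, and Keevash [14] in general. Other proofs of the last result appear in [5, 7, 15].

Sparse hypergraphs have a second obstruction, namely an edge that lies in no clique. In 2007, Yuster [22] predicted that nothing else goes wrong in random graphs. He conjectured that, for $p\ge(1+\varepsilon)\sqrt{\log n/n}$, with high probability (w.h.p.) $G(n,p)$ has a triangle packing whose *leave*, or set of uncovered edges, has size at most $3n$. He made a similar conjecture on exact decompositions of random regular graphs. Keevash's theorem reaches densities $n^{-\varepsilon}$ for a small $\varepsilon>0$. The best bounds for graphs are those of Delcourt, Kelly, and Postle [3], who obtained a linear leave for $p\ge n^{-1/3+o(1)}$ when $r=3$, and for $p\ge n^{-1/(r+0.5)+o(1)}$ when $r\ge4$.

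More is known about *fractional* decompositions, in which cliques receive non-negative weights summing to $1$ at each edge. Put
$$q=\binom rk,\qquad m=\frac{q-1}{r-k},\qquad N=p\binom nk,\qquad D=\binom{n-k}{r-k}p^{q-1}.$$
Thus $D$ is the expected number of cliques on an edge of the binomial random $k$-graph $G^{(k)}(n,p)$. Let $p^*$ be the density at which $D=(k-1/m)\log n$. This is the sharp threshold for every edge to lie in a clique.

**Conjecture 1.1** (Mahabaduge and Simkin [18] for triangles; Joos and Smith [12]). *If $p\ge(1+\varepsilon)p^*$, then w.h.p. $G^{(k)}(n,p)$ has a fractional $K_r^{(k)}$-decomposition.*

Mahabaduge and Simkin reached $p\ge n^{-4/11+o(1)}$ for triangles. Joos and Smith obtained the correct exponent for all $k$ and $r$, and Tran [19] independently showed that $p\ge Cp^*$ suffices.

We solve the integral problem, down to the critical window. Write $G^{(k)}_{\rm div}(n,p)$ for $G^{(k)}(n,p)$ conditioned on being divisible.

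**Theorem 1.2.** *Let $r>k\ge2$, $D\ge1$ and $p\le1/2$. Then w.h.p. $G^{(k)}_{\rm div}(n,p)$ has a $K_r^{(k)}$-decomposition if and only if each of its edges lies in a copy of $K_r^{(k)}$. The probability that it has a decomposition is*
$$\exp(-Ne^{-D})+o(1).$$

In particular, $p^*$ is the sharp threshold, and at $D=\log N+x$ the probability tends to $\exp(-e^{-x})$. This is an analogue for edge-decompositions of the theorems of Johansson, Kahn, and Vu [11] and Kahn [13] on perfect matchings.

Without conditioning, divisibility forces a leave of size $\Omega(n^{k-1})$. This order is attained at a lower threshold.

**Theorem 1.3.** *For $r>k\ge2$ there is $C$ such that the following holds w.h.p. for $G^{(k)}(n,p)$, whenever $\varepsilon>0$ is fixed, $D\ge1$ and $p\le1/2$.*

1. *If $D\ge(1+\varepsilon)(1-1/m)\log n$, then some $K_r^{(k)}$-packing has a leave of size at most $Cn^{k-1}$.*
2. *If $D\le(1-\varepsilon)(1-1/m)\log n$, then every packing has a leave of size $n^{k-1+\Omega(1)}$.*

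For triangles this threshold is $\sqrt{\log n/(2n)}$, so Yuster's packing conjecture holds with $Cn$ in place of $3n$. Our proof also gives the fractional statement.

**Corollary 1.4.** *Conjecture 1.1 is true.*

From the refined absorption method [3, 5] we borrow the nibble with reserves, fake edges, and the idea of cutting a leftover into bounded divisible pieces. That method then supplies each piece with an absorber, and it is the density of absorbers that limits it [3]. We remove the pieces by a non-constructive argument instead. It uses canonical paths, as in the comparison of Markov chains [6], and is similar in spirit to the enhancement method of Aizenman and Grimmett [1].

Section 2 outlines the argument, and Section 3 reduces it to two lemmas. These are proved in Sections 4 and 5. Section 6 deduces the results above.

## 2. Proof overview

**The idea:** Suppose that a packing covers everything except some bounded divisible pieces. We attach a small tree of cliques, called a flower, to each edge of a piece. The flowers let us trade the piece for a randomly placed sparse hypergraph $\Phi$. We want to show that if a random hypergraph $W$ is decomposable, then so is $W+\Phi$.

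Decomposability survives the addition of a clique. If many random cliques have just been added, then it usually also survives the deletion of a random clique, because new cliques look like old ones. We can pass from $W$ to $W+\Phi$ by boundedly many additions and deletions, each performed at a typical hypergraph. So a piece can be removed at the cost of releasing some spare cliques that were set aside in advance.

**Problem 1:** Flowers and spare cliques must look independent of $W$, although they all lie in $G$.

**Solution:** We select them by tagging subhypergraphs of $G$ independently. The resulting law has an explicit product form, and we need it only up to bounded factors.

**Problem 2:** The pieces depend on $G$, and revealing them would destroy too much randomness.

**Solution:** We never reveal them. We study the event that *some* permitted family of pieces has a decomposable complement. Each step names only a small batch of pieces, which costs a polynomial factor in probability.

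**Problem 3:** A failure probability of $n^{-A}$ is needed, but we cannot afford $\log n$ spare cliques per piece.

**Solution:** We ask only that three quarters of each batch be removed. As the pieces become sparser, each can be given more spare cliques and the batches can shrink. In the end they have size one.

## 3. Gadgets and positions

### 3.1. Notation

Let $E=\binom{[n]}k$. We identify a $k$-graph with its indicator vector in $\mathbb Z^E$, and an $r$-set with the clique on it. A *face* of a $k$-graph $X$ is a proper subset of one of its edges. We write $\Delta(X)$ for the maximum number of edges, with multiplicity, containing a $(k-1)$-set.

Let $\mathcal L\subseteq\mathbb Z^E$ be the group of divisible vectors, and write $X\equiv X'$ if $X-X'\in\mathcal L$. With $M=r!$ we have $M\mathbb Z^E\subseteq\mathcal L$. Graver and Jurkat [8] and Wilson [20] proved that, on at least $r+k$ vertices, every divisible vector is an integer combination of cliques.

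An event holds *with very high probability* (w.v.h.p.) if it fails with probability $n^{-\omega(1)}$. Put $\kappa=\log\log\log n$. In Sections 3–5, unless stated otherwise, $G$ is drawn from either model and $D=\Theta(\log n)$. The ratio $(\binom jk-1)/(j-k)$ is strictly increasing in $j>k$. Hence $m\ge k$ and
$$n^{r-j}p^{q-\binom jk}\le n^{-\Omega(1)}\qquad(k<j<r).\tag{3.1}$$

For $k\le|B|\le r$, an *extension* of $B$ is a clique $K\supseteq B$ whose edges not contained in $B$ all lie in $G$. These are its *outer edges*. Let $d(B)$ count the extensions of $B$. A *step* leads from a $k$-set to an outer edge of one of its extensions, and *distance* is measured in steps.

A $k$-graph $G$ is *tame* if

- **(G1)** $\Delta(G)\le2pn$;
- **(G2)** $d(B)\le\kappa D$ when $|B|=k$, and $d(B)\le\kappa$ when $|B|>k$.

It is *nearly tame* if it arises from a tame $k$-graph by adding a set $F$ of $O(1)$ edges. Then (G2) still holds with $O(\kappa)$ in place of $\kappa$, as one sees by classifying extensions by their intersection with $B\cup V(F)$.

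Fix $0<\delta<1$, and call an edge $e\in G$ *poor* if $d(e)\le\delta D$. Let $C_0=C_0(k,r)$ be a large constant.

- In the divisible model, put $\nu=0$. Here $G$ is *admissible* if every edge lies in a clique, at most $n^{1/8}$ edges are poor, and no two poor edges are within distance $2$.
- In the binomial model, put $\nu=C_0n^{k-1}$. Here $G$ is *admissible* if at most $n^{k-1}$ edges are poor.

A $k$-graph is *packable* if it has a packing whose leave has size at most $\nu$.

**Theorem 3.1.** *For every fixed $A$ and all large $n$, the probability that $G$ is admissible but not packable is at most $n^{-A}$.*

### 3.2. Gadgets

A *petal* on a $k$-set $f$ is a clique $K_f$ consisting of $f$ and $r-k$ new vertices. A *sun* with *centre* $K$ consists of one petal on each edge of the clique $K$. A *flower* at a $k$-set $g$ is specified by a clique $K\supseteq g$, its *stem*, and one petal on each edge of $K-g$. The edge set of a sun or flower is the union of its petals, so it is decomposable. The *fringe* of a flower is $\Phi=\sum_{f\in K-g}(K_f-f)$. We have
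$$g+\text{flower}=K+\Phi,\qquad\text{and hence}\qquad\Phi\equiv g.\tag{3.2}$$

Let $\gamma=\gamma(k,r)>0$ be small, and let $a$ be an integer that is large in terms of $k,r,A$. Implicit constants may depend on $a$, but $\gamma$ and $C_0$ do not. Set
$$\rho=D^{-\gamma},\quad \rho_1=\rho^q,\quad\rho_2=\rho,\quad x_\ell=2^{-\ell}\rho^{0.9}pn,\quad\Lambda_\ell=\lceil2^{\ell/4}\rho^{-1/2}\rceil .$$
The *levels* are the integers $0\le\ell\le\log_2x_0$. For each level $\ell$ and each set $T$ with $|T|<k$, introduce
$$\lceil\kappa2^{-\ell/2}x_0\rceil\, n^{k-1-|T|}$$
*bundles* at $T$. Each bundle is a set of $a\Lambda_\ell$ formal labels, called *cells*. The total number of cells at $T$ is $\sigma pn^{k-|T|}$, where $\sigma=\Theta(\kappa\rho^{0.4})$.

There are two kinds of *gadget* $o$. Each has a *rate* $\lambda(o)$, expressed through its numbers $v(o)$ and $e(o)$ of vertices and edges.

- A *spare* is a clique or a sun, together with a cell at a set $T$ contained in the clique or in the centre. Its rate is $n^{|T|-v(o)}p^{-e(o)}$.
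- A *hub* of colour $i\in\{1,2\}$ is a clique, its *base*, with $a$ numbered flowers at each base edge, each using its own new vertices. Its rate is $\rho_in^{k-v(o)}p^{1-e(o)}$.

**Fact 3.2.** *In a nearly tame $k$-graph, the gadgets containing a given edge have total rate at most $\rho^{1/3}$, and the hubs of colour $i$ among them have total rate at most $\kappa^{O(1)}\rho_i$. The gadgets containing two given edges have total rate at most $1/D$.*

*Proof.* A gadget can be grown from any of its edges by attaching $z$ cliques in turn, each along one edge, where $v(o)=k+z(r-k)$ and $e(o)=1+z(q-1)$. Summed over cells, the rate of a clique or sun is $\Theta(\sigma D^{-z})$, and is the same for all copies. A hub has rate $\Theta(\rho_iD^{-z})$. Each attachment can be made in $O(\kappa D)$ ways, and in $O(\kappa)$ ways if it must introduce a prescribed vertex. ∎

Given $G$, *tag* each gadget $o\subseteq G$ independently with probability $\lambda(o)/(1+\lambda(o))$. A tagged gadget is *selected* if it shares no edge with another tagged gadget. An edge of $G$ is *free* if it lies in no selected gadget. From now on, *bases* are the bases of selected hubs.

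With $\hat p=p/(1-p)$, the joint law of $G$ and the set $\mathcal T$ of tagged gadgets is proportional to
$$\hat p^{|G|}\,h(G)\prod_{o\in\mathcal T}\lambda(o),\qquad\text{where }h(G)=\prod_{o\subseteq G}(1+\lambda(o))^{-1}.\tag{3.3}$$
In the divisible model this is restricted to $G\in\mathcal L$.

### 3.3. Positions

A *piece* is a non-empty divisible set of at most $C_0$ base edges. A *position* is a pair $(\mathcal P,\mathcal I)$, where $\mathcal P$ is a family of edge-disjoint pieces and $\mathcal I$ is a set of bundles. It *withholds* the pieces in $\mathcal P$, the flowers at their edges, and the selected spares whose cells belong to bundles in $\mathcal I$. It is *realisable* if the rest of $G$ is packable.

A *catalogue* is a family of pieces such that each $(k-1)$-set is a face of at most $x_0(\log n)^{C_0}$ members. We always require it to be chosen using only the coloured bases and independent randomness. A position is *initial* if $\mathcal P$ is contained in the catalogue, each $(k-1)$-set is a face of at most $x_0$ members of $\mathcal P$, and $\mathcal I$ omits at most $n^{1/6}$ bundles.

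Theorem 3.1 is immediate from the next two lemmas.

**Lemma 3.3.** *However the catalogue is chosen, the probability that some initial position is realisable but $G$ is not packable is at most $n^{-A-1}$.*

**Lemma 3.4.** *The catalogue can be chosen so that w.v.h.p., if $G$ is admissible, then some initial position is realisable.*

## 4. Removing the pieces

Throughout this section we condition on the coloured bases and the catalogue. Let $\pi$ be the conditional probability that $G$ is not tame. Lemma 5.4, whose proof is independent of this section, gives $\mathbb E\pi=n^{-\omega(1)}$.

A *batch* of level $\ell$ and size $b$ consists of edge-disjoint pieces $P_1,\dots,P_b$ and, for each $i$ and each face $T$ of $P_i$, a bundle of level $\ell$ at $T$ assigned to $P_i$. These bundles must be distinct. If a position contains the batch, then a *successor* of it is obtained by deleting all bundles of the batch and at least $3b/4$ of its pieces.

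**Lemma 4.1.** *Fix a batch of level $\ell$ and size $b$, and any set $\mathcal C$ of positions containing it. The probability that some member of $\mathcal C$ is realisable, but no successor of any member of $\mathcal C$ is realisable, is at most*
$$(a+1)^b\big(\eta^{ab/8}+\sqrt{2\pi}\big),\qquad\text{where }\eta=\kappa^{O(1)}(1/\Lambda_\ell+p).$$

### 4.1. A simple observation

**Fact 4.2.** *Let $P'$ be a divisible $k$-graph and let $Z$ be a set of $r+k$ further vertices. Then $P'$ is an integer combination of cliques $Q$ such that $V(Q)\setminus Z$ is contained in an edge of $P'$.*

*Proof.* Process the subsets $T$ of edges of $P'$ in decreasing order of size. When we reach $T$, its link in the current vector is supported inside $Z$, and is divisible for the parameters $(k-|T|,r-|T|)$. By [8, 20], this link is an integer combination of $(r-|T|)$-subsets of $Z$. Subtract the corresponding cliques through $T$. This clears the link, and affects only $k$-sets whose part outside $Z$ is contained in $T$. ∎

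### 4.2. Proof of the key lemma

*Proof of Lemma 4.1.* For a position $\mathbf p\in\mathcal C$, let $\mathrm{Rest}(\mathbf p)$ consist of the edges of selected gadgets that $\mathbf p$ does not withhold. Let $\mathcal A$ be the family of $k$-graphs $W$ such that, for some $\mathbf p\in\mathcal C$, the union $W\cup\mathrm{Rest}(\mathbf p)$ is disjoint and packable. This family depends neither on the flowers of the batch nor on its spares. If $W_0$ is the set of free edges, then some member of $\mathcal C$ is realisable exactly when $W_0\in\mathcal A$.

Write $\Lambda=\Lambda_\ell$. We run rounds $(i,j)\in[b]\times[a]$ in lexicographic order, each lasting $\Lambda$ time steps. At each time step of round $(i,j)$, take one new cell from each bundle assigned to $P_i$, and *release* the selected spares with those cells. Let $W_t$ be $W_0$ together with all spares released by time $t$.

We also maintain a $k$-graph $\Phi^*$, initially empty. At the end of round $(i,j)$, unless $P_i$ has already been accepted, we make a *trial*. Let $\Phi$ be the union of the fringes of the $j$th flowers at the edges of $P_i$. If $W_t+\Phi^*+\Phi\in\mathcal A$, we *accept* $P_i$ and add $\Phi$ to $\Phi^*$. Otherwise the trial *fails*.

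Suppose that $W_0\in\mathcal A$. Since spares are decomposable, at all times
$$W_t+\Phi^*\in\mathcal A.\tag{4.1}$$
By (3.2), an accepted piece together with all its flowers is the disjoint union of its accepted fringes and some cliques. So a successor is realisable unless at least $ab/4$ trials fail.

A *record* is an event specifying that $W_0\in\mathcal A$, and specifying the outcomes of all trials up to the end of some round. There are at most $(a+1)^b$ complete records. Let $\mathcal F_t$ be generated by $W_t$ and the selected gadgets not released by time $t$. These $\sigma$-algebras decrease with $t$. For a record $H$ ending at time $s$, put
$$u(H)=\mathbb E\big[\mathbb P(H\mid\mathcal F_s)^2\big].$$
Then $\mathbb P(H)^2\le u(H)\le1$, and extending a record cannot increase $u$.

**Claim.** *If $H'$ extends $H$ by one round with a failed trial, then $u(H')\le\eta\,u(H)+\pi$.*

The claim gives $u\le\eta^{ab/4}+2\pi$ for every record with at least $ab/4$ failures, which proves the lemma.

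*Proof of claim.* Let $H$ end at time $s$, let $P$ be the piece of the next round, and put $f_t=\mathbb P(H\mid\mathcal F_t)$. Martingale increments are orthogonal, so we can fix $t\in[s,s+\Lambda-1]$ with
$$\mathbb E(f_t-f_{t+1})^2\le u(H)/\Lambda.\tag{4.2}$$
A trial that fails at the end of the round would also have failed at time $t$. By Jensen's inequality,
$$u(H')\le\mathbb E\big[f_t^2\,\mathbf 1(W_t+\Phi^*+\Phi\notin\mathcal A)\,\mathbf 1(G\text{ tame})\big]+\pi.\tag{4.3}$$

*Step 1: the conditional law.* Let $\tau$ be the tuple of flowers used in this trial, and let $Y$ be the set of spares released at time $t+1$. Condition on all remaining data about the selected gadgets unreleased at time $t$, and let $\Xi$ be the edge set so revealed. Then $G$ is the disjoint union of $\Xi$, $W_t$, $Y$ and $\tau$.

For $W$ disjoint from $\Xi$, let $R_t(W)$ be the sum of $\prod_{o\in\mathcal T}\lambda(o)$ over the sets $\mathcal T$ of gadgets in $W$ with the following property: every member that is edge-disjoint from the others is a spare whose cell is used by time $t$. By (3.3), the probability of a possible triple $(W_t,Y,\tau)$ is proportional to
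$$\hat p^{|G|}h(G)R_t(W_t)\prod_{o\in Y}\lambda(o).$$

Given $W_t=W$, the law of the tags inside $W$ does not depend on $Y$ or $\tau$. These tags determine whether $H$ occurs. So $f_t$ is a function $f_t(W)$, defined for every $W$ disjoint from $\Xi$, and the same is true of $f_{t+1}$. By (4.1),
$$f_t(W)=0\quad\text{whenever }W+\Phi^*\notin\mathcal A.\tag{4.4}$$

Let $w(W)$ be a suitable constant times $\hat p^{|W|}h(\Xi\cup W)R_t(W)$, with $w(W)=0$ for $W\notin\mathcal L$ in the divisible model. Let $n_\tau$ count the ways to choose a flower in $K_n^{(k)}$ at each edge of $P$. Suppose that $\Xi\cup W$ is nearly tame. Then the following hold.

1. For each value $\tau_0$, we have $\mathbb P(W_t=W,\tau=\tau_0)=O(w(W)/n_\tau)$.
2. We have $\mathbb P(W_t=W)=\Omega(w(W))$.
3. If $o$ is a spare edge-disjoint from $\Xi\cup W$, whose cell is at $T$ and is used at time $t+1$, then $\mathbb P(W_t=W,Y=\{o\})=\Omega(w(W)n^{|T|-v(o)})$.
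4. If $F\in\mathcal L$ is a set of $O(1)$ edges outside $\Xi\cup W$, then $w(W)=O(p^{-|F|}w(W+F))$.

For (1), note that $h$ is decreasing. Also, only $O(1)$ cells are used at time $t+1$, so
$$\sum_Y\prod_{o\in Y}\lambda(o)\hat p^{e(o)}\le\exp\Big(\sum_o\lambda(o)\hat p^{e(o)}\Big)=O(1).$$
For (2)–(4), Fact 3.2 shows that adding $O(1)$ edges changes $h$ by a bounded factor. Moreover, by (G1), all but an $O(p)$ proportion of the choices of $\tau$ are compatible with the other data. Finally, $R_t$ is increasing in $W$.

*Step 2: the path.* On new vertices, take a stem $K_e$ for each $e\in P$, and a set $Z$ of size $r+k$. The $k$-graph $P'=\sum_{e\in P}(K_e-e)$ is divisible. Fact 4.2 gives an identity of multisets
$$P'+\sum_{Q\in\mathcal Q^-}Q=\sum_{Q\in\mathcal Q^+}Q$$
with $O(1)$ cliques, each meeting $V(P)$ in a face of $P$. Regard the two sides as two partitions of one multiset, and put a separate petal $K_f$ on each of its elements $f$. For a part $Q$, write $\widehat Q=\sum_{f\in Q}(K_f-f)$.

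Embed this structure in $[n]$ by a uniformly random injection fixing $V(P)$. Up to an error $O(1/n)$ in total variation, $\widehat{P'}$ is distributed as the union $\Phi$ of the fringes of a uniformly chosen $\tau$.

Fix $W$ with $\Xi\cup W$ tame. Call the embedding *clean* if no edge of a petal lies in $\Xi\cup W$. Every such edge contains a new vertex, so (G1) shows that the embedding is clean with probability $1-O(p)$. By (1) and (2), the exceptions contribute $O(p)\,\mathbb Ef_t^2$ to (4.3).

For a clean embedding, pass from $W$ to $W+\Phi$ by first adding $\widehat Q$ for each $Q\in\mathcal Q^+$, and then deleting $\widehat Q$ for each $Q\in\mathcal Q^-$. Consecutive $k$-graphs on this path have the form $V$ and $V+\widehat Q$. Since $S=Q+\widehat Q$ is a sun, we may use
$$|f_t(V)-f_t(V+\widehat Q)|\le|f_t(V)-f_{t+1}(V+S)|+|f_t(V+\widehat Q)-f_{t+1}(V+\widehat Q+Q)|.$$
If $W+\Phi^*+\Phi\notin\mathcal A$, then $f_t(W+\Phi)=0$ by (4.4). In that case $f_t(W)^2$ is at most a constant times a sum of $O(1)$ terms of the form
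$$\psi(V,o)=\big(f_t(V)-f_{t+1}(V+o)\big)^2.$$
Here $o$ is a clique or a sun, edge-disjoint from $\Xi\cup V$, and it meets $V(P)$ in a face $T$ of $P$. We regard $o$ as a spare with the cell at $T$ used at time $t+1$. Furthermore $V=W+F$, where $F\in\mathcal L$ is a union of some number $j$ of the sets $K_f-f$. The new vertices of these $j$ petals lie outside $o$.

*Step 3: congestion.* Fix one such term, and fix values of $V$ and $o$ with $\Xi\cup V$ nearly tame. The embedding produces $o$ with probability $O(n^{|T|-v(o)})$. Expose the new vertices of the $j$ petals last. By (G2), the conditional probability that $F\subseteq V$ is
$$O(\kappa Dn^{k-r})^j=\kappa^{O(1)}p^{|F|}.$$
This cancels the factor $p^{-|F|}$ in (4). By (1), the contribution of this term to (4.3) is therefore at most
$$\kappa^{O(1)}\sum_{V,o}w(V)\,n^{|T|-v(o)}\psi(V,o).$$
By (3), this is at most $\kappa^{O(1)}\mathbb E(f_t-f_{t+1})^2$.

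Now average over the conditioning of Step 1, and apply (4.2) together with $\mathbb Ef_t^2\le u(H)$. This proves the claim and the lemma. ∎

### 4.3. Proof of Lemma 3.3

Put $b_\ell=\lceil\log n/(4(\ell+\log\log n))\rceil$. Since $x_0\ge n^{1/2-o(1)}$, we have
$$b_\ell\le\max\{1,x_\ell/4\},\qquad\tfrac14\log n\le b_\ell(\ell+\log\log n)\le2\log n.\tag{4.5}$$

A *play* starts from an initial position and proceeds through the levels in order. At level $\ell$, each $(k-1)$-set $S$ has one turn, in a fixed order. During this turn, as long as more than $x_\ell/4$ of the current pieces with face $S$ are untried in this turn, we make a *move*. A move chooses a batch of level $\ell$, consisting of $b_\ell$ such pieces and some current bundles, and passes to any successor. These rules do not refer to realisability, so our conditioning determines the set of plays.

Suppose that at the start of level $\ell$ every $(k-1)$-set is a face of at most $x_\ell$ pieces. After its turn, $S$ is a face of at most $x_\ell/4$ untried pieces and at most $x_\ell/4$ tried ones. So the supposition holds at the next level, and a finished play has no pieces. A play has at most $n^{k+1}$ moves.

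Each piece is tried at most $kC_0$ times per level. Hence level $\ell$ uses at most $kC_0x_\ell n^{k-1-|T|}$ bundles at $T$, which is a vanishing proportion of the supply. The supply also exceeds $n^{1/5}$, so at least half of it is always available.

Choose a random batch as follows. Pick $\ell$ and $S$ uniformly, then a uniformly random set of $b_\ell$ catalogue members with face $S$, and then uniformly random bundles of level $\ell$ at their faces. For any unfinished play, the result is a legal choice for the next move with probability at least
$$n^{-k}\big(2^{-\ell}(\log n)^{-C_0-1}\big)^{b_\ell}\ge n^{-C_1},\qquad C_1=k+2C_0+2.$$

Let $\mathcal E_j$ be the event that some unfinished play with $j$ moves ends in a realisable position, but no play with $j+1$ moves does. For each batch, apply Lemma 4.1 to the final positions of those plays with $j$ moves for which this batch is legal. We have $\eta\le e^{-c(\ell+\log\log n)}$, where $c>0$ is independent of $a$. Averaging over the random batch and using (4.5), we obtain
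$$n^{-C_1}\mathbb P(\mathcal E_j)\le n^{-ca/40}+n^{o(1)}\sqrt\pi.$$

If an initial position is realisable and no $\mathcal E_j$ occurs, then a position without pieces is realisable. Its withheld spares are decomposable, so $G$ is packable. Summing over $j$, removing the conditioning, and taking $a$ large completes the proof. ∎

## 5. Random hypergraphs have an initial position

### 5.1. Tools

Besides Chernoff's and Harris's inequalities, we use the following results.

**(T1)** (Kim and Vu [16].) Let $Y$ be a multilinear polynomial of bounded degree with non-negative coefficients in $n^{O(1)}$ independent indicators. Suppose that $\mathbb EY\le y$, and that all partial derivatives of positive order have expectation at most $n^{-\Omega(1)}y$. Then w.v.h.p. $Y=\mathbb EY\pm o(y)$.

**(T2)** (See [10, Theorem 2.14 and Lemma 2.46].) Let $Y$ count the members of a set family contained in a binomial random set. Let $\mu=\mathbb EY$, and let $\bar\mu$ be the expected number of ordered intersecting pairs present, including equal pairs. For $0\le x\le1$,
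$$\mathbb P(Y\le(1-x)\mu)\le e^{-\varphi(x)\mu^2/\bar\mu},\qquad\varphi(x)=x+(1-x)\log(1-x)\ge x^2/2.$$
The probability that at least $\mu+t$ disjoint members are present is at most $e^{-t^2/(2\mu+t)}$.

**(T3)** (Alon, Kim, and Spencer [2].) Let $Y$ be a function of independent indicators with means $p_i$, each of which can change $Y$ by at most a constant $C$. Suppose that $Y$ can be determined by adaptive queries so that the queried indicators always satisfy $C^2\sum p_i\le v$. Then $\mathbb P(|Y-\mathbb EY|>t)\le2e^{-t^2/(4v)}$ for $t=o(v)$.

**(T4)** (Nibble with reserves; Delcourt and Postle [4], stated as [5, Theorem 2.8].) For $q\ge2$ and $\beta\in(0,1)$ there is $\alpha>0$ such that the following holds for large $d$. Let a $q$-graph with codegrees at most $d^{1-\beta}$ be the union of $H_1$ and $H_2$. Suppose that $H_1$ has vertex set $V_1$, with all degrees in $[(1-d^{-\beta})d,d]$. Suppose that each edge of $H_2$ has exactly one vertex in $V_1$, and that degrees in $H_2$ are at least $d^{1-\alpha}$ on $V_1$ and at most $d$ elsewhere. Then some matching covers $V_1$.

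**(T5)** (Haxell [9].) If the vertices of a graph of maximum degree $d\ge1$ are partitioned into classes of size at least $2d$, then some independent set meets every class.

We take $\beta=0.04$ in (T4), and fix $\gamma$ so that $\gamma q^2<\min\{\alpha,0.01\}$.

### 5.2. Conditioning on divisibility

In this subsection we assume only that $n^{-0.6}\le p\le1/2$. The dual group $\Gamma$ of $\mathbb Z^E/\mathcal L$ consists of the maps $\chi:E\to\mathbb Z_M$ that sum to zero on every clique. Let $|\chi|$ be the size of the support of $\chi$. Call $y\in[0,1]^E$ *mixing* if
$$\sum_{e\in\operatorname{supp}\chi}y_e(1-y_e)\ge n^{-3/4}|\chi|\qquad\text{for all }\chi\in\Gamma.$$

**Fact 5.1.** *If $Y$ contains each $e$ independently with probability $y_e$, and $y$ is mixing, then $\mathbb P(Y\equiv U)=(1\pm n^{-\omega(1)})/|\Gamma|$ for every $U$. Moreover, w.v.h.p. a binomial random set of density $x\ge n^{-3/4}$ contains at least an $x/2$ proportion of every support.*

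*Proof.* Let $\chi\ne0$. Every clique through an element of the support contains another such element, so $|\chi|=\Omega(n)$. Some $(r-k)$-set $B$ meets only $O(|\chi|/n)$ elements of the support. The values on the $k$-sets meeting $B$ determine $\chi$, by considering the cliques $e\cup B$. So at most $\exp(O(s\log n/n))$ elements of $\Gamma$ have $|\chi|=s$. Consequently
$$\sum_{\chi\ne0}\exp\big(-\Omega(n^{-3/4}|\chi|)\big)=n^{-\omega(1)}.\tag{5.1}$$
The Fourier coefficient of $Y$ at $\chi$ has modulus at most $\exp(-\Omega(\sum_{e\in\operatorname{supp}\chi}y_e(1-y_e)))$. The two assertions follow from (5.1), by Fourier inversion and by Chernoff's inequality respectively. ∎

**Lemma 5.2.** *Let $Z\subseteq E$ be an independent binomial random set of density $\zeta=n^{-1/8}$, and fix a set $F$ of $O(1)$ elements of $E$. The laws of $(Z,G\setminus(Z\setminus F))$ in the two models differ by $n^{-\omega(1)}$ in total variation.*

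*Proof.* W.v.h.p. the vector $p\mathbf 1_{Z\setminus F}$ is mixing. For such $Z$, the probability of divisibility is $(1\pm n^{-\omega(1)})/|\Gamma|$, whatever happens outside $Z\setminus F$. ∎

In particular, $G'=G\setminus Z$ is essentially binomial in both models. If $D=O(\log n)$, this thinning changes $D$ by only $o(1)$.

**Lemma 5.3.** *Let $p=p_1+p_2$ with $p_1,p_2\ge n^{-0.6}$. In either model there is a coupling under which w.v.h.p. $G$ is the disjoint union of $G_1\sim G^{(k)}_{\rm div}(n,p_1)$ and a $k$-graph $G_2$ drawn from the same model as $G$ with density $p_2$.*

*Proof.* Put each $k$-set independently into $G_1$, $G_2$ or neither, with probabilities $p_1$, $p_2$ and $1-p$. Condition on $G_1\in\mathcal L$, and in the divisible model also on $G_2\in\mathcal L$. Fourier inversion on $\Gamma$ or $\Gamma^2$, with (5.1), shows that this event has probability $(1\pm n^{-\omega(1)})|\Gamma|^{-1}$ or $(1\pm n^{-\omega(1)})|\Gamma|^{-2}$ respectively.

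Consider any one of $G_1+G_2$, $G_1$ and $G_2$. Under its intended law, Fact 5.1 and Lemma 5.2 show that w.v.h.p. both it and its complement contain at least a third of their expected share of every support. Given such a value, the remaining independent choices are mixing. By Fact 5.1 and Bayes' formula, this value has its intended probability up to a factor $1\pm n^{-\omega(1)}$. So all three marginals are correct up to $n^{-\omega(1)}$ in total variation. ∎

### 5.3. Concentration of extensions

A *window* is a set $\{S\cup\{v\}:v\in I\setminus S\}$, where $|S|=k-1$ and $I$ is an interval of length $\lceil\log^2n\rceil$. Its *ball* consists of the window and all edges within distance $10$ of it. A $k$-set $f$ is *typical* if $|d(f)-D|\le D^{0.9}$. Put $b=\lceil D^{1/4}\rceil$.

**Lemma 5.4.** *W.v.h.p. $G$ is tame and has the following properties.*

- **(G3)** *For any $k$-sets $f,f'$, possibly equal, at most $\kappa$ extensions of $f$ share an outer edge with an extension of $f'$ (other than themselves, if $f=f'$).*
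- **(G4)** *Each edge is an outer edge of at most $\kappa D/p$ extensions of $k$-sets.*
- **(G5)** *Each ball has fewer than $2b$ atypical members.*

*Proof.* First consider the binomial model, and let $\kappa_0\to\infty$ sufficiently slowly. Property (G1) follows from Chernoff's inequality. The count in (G4) has mean $\Theta(D/p)$, and (3.1) bounds its expected derivatives by $n^{-\Omega(1)}D/p$. So (T1) applies.

For (G2), suppose that $|B|>k$ and $d(B)>r!\kappa_0^r$. The sunflower lemma gives $\kappa_0$ extensions of some $B'\supseteq B$, with $|B'|<r$, that are disjoint outside $B'$. By (3.1), this has probability $n^{-\omega(1)}$. Given this bound, a $k$-set with more than $\kappa D$ extensions has $\kappa_0D$ extensions that are disjoint outside it. By (T2), w.v.h.p. this does not happen.

For (G3), the bound just proved lets us disregard pairs in which the extension of $f$ meets $f'\setminus f$, or vice versa. These involve only $\kappa_0^{O(1)}$ extensions. Among the other pairs, the expected number sharing a vertex outside $f\cup f'$ is $n^{-\Omega(1)}$. Indeed, given the first clique, the second either introduces a new vertex, so that (3.1) applies, or needs a further edge, which costs a factor $p$. Hence w.v.h.p. there are fewer than $\kappa_0$ such pairs that are mutually disjoint outside $f\cup f'$. Every such pair meets a maximal disjoint family outside $f\cup f'$, which again leaves $\kappa_0^{O(1)}$ extensions.

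For (G5), suppose that $b$ members of a ball, which we call roots, deviate in the same direction. Join each root to the window by at most ten extensions, and expose these in order. Each has $(\log n)^{O(1)}$ possible intersections with the vertices already used, and then at most $D$ expected completions. So the expected number of such configurations is $(\log n)^{O(b)}=n^{o(1)}$.

Fix a configuration. Let $Y$ count the extensions of the roots whose other vertices avoid the $O(b)$ vertices of the roots and joining cliques. Then $Y$ is independent of the configuration, with $\mu=bD-o(1)$. The computation for (G3) gives $\bar\mu=\mu+o(1)$. By (G2), $Y$ omits $O(b\kappa)$ extensions per root. By (G3), deleting another $b\kappa$ per root makes the rest disjoint. So (T2) bounds the probability of either deviation by $\exp(-\Omega(bD^{0.8}))=n^{-\omega(1)}$.

Now consider the divisible model. If $G$ violates (G1) or (G4), then with probability at least $1/2$ three quarters of the offending objects survive in $G'$. The estimates above have room for this loss. A violation of (G2) or (G3) is witnessed by $(\log n)^{O(1)}$ edges. Given (G2), only $(\log n)^{O(1)}$ edges lie within distance $11$ of a window. So violations of these properties and of (G5) also persist in $G'$ with probability $1-o(1)$. Lemma 5.2 finishes the proof. ∎

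**Lemma 5.5.** *For each $\varepsilon>0$ and all sufficiently small $\delta$, the expected number of edges with $d(e)\le2\delta D$ is at most $Ne^{-(1-\varepsilon)D}$. The expected number of pairs of such edges within distance $2$ is at most $Ne^{-2(1-\varepsilon)D}$.*

*Proof.* Argue as for (G5), with one or two roots. The expected number of configurations is at most $N(\log n)^{O(1)}$, and in (T2) we have $\varphi(x)\to1$ as $x\to1$. In the divisible model, a configuration survives in $G'$ with probability $1-o(1)$, and thinning cannot increase $d(e)$. ∎

### 5.4. Concentration of gadgets

Give free edges *status* $0$, and base edges of colour $i$ status $i$. Let $d_i(f)$ count the extensions of $f$ whose outer edges all have status $i$.

**Lemma 5.6.** *There are deterministic numbers $s_0=1-o(1)$, $s_1=\Theta(\rho_1)$ and $s_2=\Theta(\rho_2)$ with the following property. Call $f$ good if it is typical and $d_i(f)=s_i^{q-1}D\pm D^{0.95}$ for $i=0,1,2$, and bad otherwise. Then w.v.h.p.*

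- **(H1)** *each ball has at most $8b$ bad members;*
- **(H2)** *$d(f)-d_0(f)\le\delta D/2$ for every $k$-set $f$;*
- **(H3)** *each $(k-1)$-set lies in at most $\kappa^{O(1)}\rho_ipn$ base edges of colour $i$.*

*Proof.* Fix $G$ as in Lemma 5.4. Property (H3) follows from (G1), Fact 3.2 and Chernoff's inequality.

The gadgets meeting outer edges of extensions of $f$ have total rate $O(\kappa\rho^{1/3}D)$, and each meets $O(\kappa)$ of these extensions. So (H2) fails at $f$ with probability at most $(\kappa^{O(1)}\rho^{1/3})^{\Omega(D/\kappa)}=n^{-\omega(1)}$.

For (H1), we first compute means. Grow gadgets from a typical edge as in Fact 3.2. By (G2) and (G5), each attachment has $D\pm2D^{0.9}$ choices that avoid earlier vertices and atypical edges. Gadgets containing an atypical edge form a proportion $O(D^{-1/2})$. Hence, for each shape of gadget and each role of the edge in it, the total rate is the same for all typical edges, up to a factor $1\pm O(D^{-0.1})$. In particular, the total rate through a typical edge is $(1\pm O(D^{-0.1}))\sigma^*$ for a deterministic $\sigma^*=o(1)$.

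By Fact 3.2, any $O(1)$ edge-disjoint gadgets with typical edges are all selected with probability
$$(1\pm O(D^{-0.1}))\prod_o\lambda(o)e^{-\sigma^*e(o)}.$$
Sum this over the gadgets through given distinct typical edges. Overlapping or coinciding choices have total rate $O(1/D)$. Using inclusion–exclusion for status $0$, we find that any $q-1$ distinct typical edges all have status $i$ with probability $s_i^{q-1}\pm O(D^{-0.1})$, for numbers $s_i$ as stated. Therefore every typical $f$ satisfies
$$\mathbb E\,d_i(f)=s_i^{q-1}D\pm O(D^{0.9}).$$

Now fix $i$ and $b$ typical members of a ball. By (G3), after discarding at most $b\kappa$ extensions of each, we may assume that no two of their extensions share an outer edge. Let $Y$ count the remaining extensions whose outer edges all have status $i$. Changing one tag changes $O(1)$ statuses, and so changes $Y$ by $O(1)$.

To determine $Y$, first query all gadgets meeting these $O(bD)$ outer edges. Then, for each tagged gadget found that is edge-disjoint from the others found, query all gadgets meeting it. The total rate queried is $O(bD\rho^{1/3})$. So (T3), with $v=bD$, gives
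$$\mathbb P\big(|Y-\mathbb EY|>bD^{0.95}/2\big)\le\exp(-\Omega(D^{1.15})).$$
A ball has $n^{o(1)}$ subsets of size $b$. Hence w.v.h.p., for each status and each direction, fewer than $b$ typical members deviate. Together with (G5), this gives (H1). ∎

### 5.5. Local generators

The next lemma is an algebraic version of the refiner theorem in [5]. That theorem needs codegree $n^{1-1/k}\log n$, which is too large for us when $r=k+1$. The use of several independent sparse random hypergraphs is inspired by Keevash [15].

**Lemma 5.7.** *There are $c,C>0$, depending only on $k$ and $r$, such that the following hold for large $n$.*

1. *Some $X_0\subseteq E$ with $|X_0|\le Cn^{k-1}$ and $\Delta(X_0)\le n^{1-1/m-c}$ generates $\mathbb Z^E/\mathcal L$.*
2. *Let $X\subseteq E$ and $\Delta\ge\max\{\Delta(X),n^{1-1/m-c}\}$. There is a family of $k$-graphs $B$, called bags, that cover $X$, each have at most $C$ edges, and satisfy $\Delta(\sum_BB)\le C\Delta$. Every $U\in\mathcal L$ supported on $X$ is congruent modulo $M$ to a sum $\sum_BZ_B$, where $Z_B\in\mathcal L$ is supported on $B$.*

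*Proof.* Consider a fringe at $g$, and let $e(I)$ be the number of its edges inside a vertex set $I$. A petal with $y\ge1$ new vertices in $I$ contributes at most $my$ edges. It contributes at most $m(y-1)+1\le my-1$ if its $k$-set of attachment is not contained in $I$. A petal with $j\ge k$ vertices in $I$ contributes at most $m(j-k)+1$. Summing over the petals gives
$$e(I)\le m(|I|-k)-1\ \text{ if }I\supsetneq g,\qquad e(I)\le m(|I|-k)+1\ \text{ if }e(I)>0.\tag{5.2}$$

Put $c=1/(12mq^2)$, $\theta=n^{-1/m-3c}$, $t_0=\lceil r/c\rceil$ and $t=(2q+1)t_0$. Take independent $R_1,\dots,R_t\sim G^{(k)}(n,\theta)$. By (5.2),
$$n^{k-|I|}\theta^{-e(I)}\le n^{-\Omega(1)}\ \text{ if }I\supsetneq g,\qquad n^{k-1-|I|}\theta^{-e(I)}\le n^{-3/8}\ \text{ if }e(I)>0.\tag{5.3}$$
The first bound and (T1) show that w.v.h.p. every $g$ has $(1\pm o(1))\mu$ flowers whose fringe lies in $R_i$, where $\mu$ is the mean. Let $\phi_i(g)$ be the fringe of a uniformly random such flower, chosen independently for all $i$ and $g$.

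Fix a $(k-1)$-set $S$. Count the flowers at members of $X$ whose fringe lies in $R_i$ and has face $S$, and divide by $\mu$. This polynomial has mean $O(\Delta)$. In a derivative, let $I$ consist of $S$ and the vertices of the differentiated edges. Flowers whose root is not contained in $I$ contribute $O(\Delta n^{k-1-|I|}\theta^{-e(I)})$ to its expectation. The others contribute $O(n^{k-|I|}\theta^{-e(I)})$. The same calculation applies with $(E,n)$ in place of $(X,\Delta)$. By (5.3), (T1) and Chernoff's inequality, w.v.h.p.
$$\Delta\Big(\sum_{g\in X}\phi_i(g)\Big)=O(\Delta),\qquad\Delta\Big(\sum_{g\in E}\phi_i(g)\Big)=O(n),\qquad\Delta(R_i)\le2\theta n.\tag{5.4}$$

By (3.2), $R_1$ generates $\mathbb Z^E/\mathcal L$. This group has order $e^{O(n^{k-1})}$, so a minimal generating subset of $R_1$ proves (1).

For (2), extend each $\phi_i$ linearly. For each $i$, consider the system of generators $\phi_i(Q)$, where $Q$ ranges over all cliques. For each pair $\{i,j\}$, consider the system of generators $\phi_i(g)-\phi_j(g)$, where $g\in E$. All generators lie in $\mathcal L$. The bag of a generator is the union of the fringes in its definition.

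Process each system separately, in a uniformly random order. Call a $(k-1)$-set *saturated* once it is a face of at least $n^{1-1/m-c}$ kept bags. *Keep* a generator if its bag has no saturated face and it is not in the span, modulo $M$, of those already kept. A generator outside the final span is *missed*.

Each kept generator at least doubles the span, so $O(\theta n^k)$ are kept. Hence $O(n^{k-1-2c})$ sets become saturated. By (5.4), an $O(n^{-2c})$ proportion of the generators is missed. By symmetry, each fixed generator is missed with probability $O(n^{-2c})$. Here we count a whole system as missed if one of its fringes is undefined.

Systems with disjoint index sets are independent. A union bound therefore gives an outcome satisfying (5.4) and the following two properties. For each clique $Q$, fewer than $t_0$ of the generators $\phi_i(Q)$ are missed. For each $g$, there are no $t_0$ disjoint pairs $\{i,j\}$ with $\phi_i(g)-\phi_j(g)$ missed. The second property gives a set $I_g$ of at least $t-2t_0$ indices containing no such pair.

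Let $\mathcal S$ be generated by $M\mathbb Z^E$ and all kept generators. Define a homomorphism $\phi:\mathbb Z^E\to\mathbb Z^E/\mathcal S$ by $\phi(g)=\phi_i(g)+\mathcal S$ for any $i\in I_g$. For each clique $Q$, some $i\in\bigcap_{g\in Q}I_g$ has $\phi_i(Q)\in\mathcal S$. So $\phi$ vanishes on cliques, and therefore on $\mathcal L$.

Choose $i(g)\in I_g$ for each $g\in X$. If $U\in\mathcal L$ is supported on $X$, then
$$U-\sum_{g\in X}U(g)\big(g-\phi_{i(g)}(g)\big)\in\mathcal S.$$
The kept bags, together with the bags $\{g\}\cup\phi_{i(g)}(g)$ for $g\in X$, are as required. ∎

### 5.6. Proof of Lemma 3.4

Assume that $G$ is admissible and that the conclusions of Lemmas 5.4 and 5.6 hold.

*Step 1: exceptional edges.* In the divisible model, cover each poor edge by a clique. These cliques are edge-disjoint by admissibility. Call a selected gadget *broken* if it shares an edge with one of them. There are $O(n^{1/8})$ broken gadgets. In the binomial model nothing is broken, and we instead put the poor free edges into the leave.

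Call an edge *awkward* if it is bad, or lies in a broken gadget or in one of these cliques. By (H1), there are $O(b)$ awkward edges within distance $2$ of any $k$-set.

Consider in turn each remaining awkward edge $e$ that lies in no unbroken selected gadget. It is not poor, so $d_0(e)\ge\delta D/2$ by (H2). Only $O(\kappa b)$ of these extensions contain an edge already covered or put into the leave. Cover $e$ by one of the others.

*Step 2: the nibble.* Let $V_1$ be the set of remaining free edges, all of which are good. Let $H_1$ consist of the cliques inside $V_1$. Let $H_2$ consist of the cliques with one edge in $V_1$ whose other edges are base edges of unbroken hubs of colour $1$.

The degrees in $H_1$ are $s_0^{q-1}D\pm2D^{0.95}$. The degrees in $H_2$ are at least $s_1^{q-1}D/2\ge D^{1-\alpha}$ on $V_1$, and at most $\delta D/2$ elsewhere by (H2). Codegrees are at most $\kappa$. So (T4) gives a packing that covers $V_1$.

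Let $U$ be the set of uncovered base edges of unbroken hubs of colour $1$. Besides $U$, there remain only unbroken spares, the flowers of unbroken hubs, and the bases of unbroken hubs of colour $2$. All of these are decomposable.

Choose $J$ supported on $X_0$, with entries in $[0,M-1]$, such that $U+J\in\mathcal L$. In the divisible model we take $J=0$. Apply Lemma 5.7(2) to the union $X$ of $X_0$ and all bases of colour $1$. By (H3), we may take $\Delta=\kappa^{O(1)}\rho^qpn$. The bags depend only on the coloured bases.

*Step 3: representing arbitrary $k$-sets.* For each $k$-set $g$, list the bags containing it as $B_1,\dots,B_z$. Create $M$ *demands* of type $(g,i)$ for each $0\le i<z$. The demands form a multiset of $k$-sets of maximum codegree $O(\Delta)$.

For each demand at $g$, sample $\lceil\log^2n\rceil$ independent *candidates* as follows. Choose a uniformly random clique $K\supseteq g$ in $K_n^{(k)}$. For each $f\in K-g$, choose uniformly an extension $K_f$ counted by $d_2(f)$. The candidate is void if some $d_2(f)<s_2^{q-1}D/2$, or if the sets $K_f-f$ are not edge-disjoint.

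Otherwise, its *positive part* is $\sum_f(K_f-f)$, and its *negative part* consists of the other edges of the bases that the positive part meets. These parts are congruent to $g$ and $-g$ modulo $\mathcal L$. The sampling uses only the coloured bases.

Applying (H1) to windows shows that the bad $k$-sets have maximum codegree $o(n)$. So all $f\in K-g$ are good with probability $1-o(1)$. By (G3) and the bound on awkward edges, a candidate is then non-void and avoids broken hubs with probability $1-o(1)$.

For a fixed $f$, the sum of $\mathbb P(f\in K-g)$ over all demands is $O(\Delta/n)$. By (G4), the expected number of candidates meeting a given base is therefore at most
$$O\Big(\log^2n\cdot\frac\Delta n\cdot\frac{\kappa D/p}{\rho^{q-1}D}\Big)=\kappa^{O(1)}\rho\log^2n.$$
By Chernoff's inequality, w.v.h.p. each base meets at most $\rho^{1/2}\log^2n$ candidates, and at least half the candidates of each demand are non-void and avoid broken hubs. By (T5), we can choose one such candidate per demand so that no base is used twice.

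*Step 4: the pieces.* Write $U+J=\sum_BZ_B$ modulo $M$. For a $k$-set $g$ with bags $B_1,\dots,B_z$, put $y_0=J(g)$. For $i\ge1$, let $y_i\in[0,M-1]$ be the residue of
$$U(g)+J(g)-\sum_{j\le i}Z_{B_j}(g).$$
Then $y_z=0$.

If $g\in U$, give $g$ to $B_1$. For each $0\le i<z$, take $y_i$ of the chosen candidates of type $(g,i)$. Give their positive parts to $B_{i+1}$. Give their negative parts to $B_i$ if $i\ge1$, and to the leave if $i=0$.

The set $P_B$ of edges given to a bag $B$ satisfies $P_B\equiv Z_B\equiv0$. These sets are edge-disjoint, and their sizes are at most a constant $C'=C'(k,r)$. The leave is empty in the divisible model, and has size at most $n^{k-1}+Mq^3|X_0|\le\nu$ in the binomial model.

Let $\mathcal P$ consist of the non-empty sets $P_B$, and let $\mathcal I$ consist of the bundles with no broken spare. Then $(\mathcal P,\mathcal I)$ is realisable, and $\mathcal I$ omits $O(n^{1/8})$ bundles. By (H3), each $(k-1)$-set lies in at most $x_0$ base edges, so it is a face of at most $x_0$ members of $\mathcal P$.

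It remains to define the catalogue. Let $E_B$ contain the base edges of colour $1$ whose first bag is $B$. For each $g$ whose $i$th bag is $B$, let it also contain both parts of all non-void candidates of types $(g,i-1)$ and $(g,i)$. Then $P_B\subseteq E_B$ and $|E_B|=O(\log^2n)$. Each base edge lies in $O(\log^2n)$ of the sets $E_B$.

Take all pieces with at most $C'$ edges that lie in some $E_B$. For $C_0\ge2C'+3$, this family satisfies the bound in the definition of a catalogue. It depends only on the coloured bases and the sampled candidates. On outcomes where the construction or this bound fails, use the empty catalogue. Now $(\mathcal P,\mathcal I)$ is initial, as required. ∎

## 6. Proofs of the main results

**Fact 6.1.** *Suppose that $1\le D=O(\log n)$. Let $Y$ count the edges that lie in no clique, and put $\mu=Ne^{-D}$. In both models $\mathbb P(Y=0)=e^{-\mu}+o(1)$, and if $\mu\to\infty$, then w.h.p. $Y\ge\mu/2$.*

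*Proof.* In the binomial model, (T2) and the overlap estimate from Lemma 5.4 show that $j$ given $k$-sets are all counted by $Y$ with probability at most $(1+o(1))(pe^{-D})^j$. For pairwise disjoint $k$-sets, Harris's inequality gives a matching lower bound. So the $j$th factorial moment of $Y$ is $(1+o(1))\mu^j$, and both assertions follow.

In the divisible model, Lemma 5.2 gives these assertions for the corresponding count $Y'$ in $G'$. Clearly $\mathbb P(Y>0,Y'=0)\le\zeta$. An edge counted by $Y'$ but not by $Y$ lies in a clique $K\subseteq G$ that meets $Z$. Apply Lemma 5.2 with $F=K$, and apply (T2) to the extensions whose outer edges avoid $K$. This bounds the expected number of such edges by $O(\zeta D\mu)+n^{-\omega(1)}$, which suffices. ∎

*Proof of Theorems 1.2 and 1.3.* First suppose that $D=O(\log n)$.

For Theorem 1.2, put $\varepsilon_0=1/(100k)$. If $D\le(1-\varepsilon_0)\log N$, then w.h.p. some edge lies in no clique, by Fact 6.1. Otherwise apply Lemma 5.5 with $\varepsilon_0$. The expected number of poor edges is at most $N^{2\varepsilon_0}=o(n^{1/8})$, and w.h.p. no two are within distance $2$. So w.h.p. $G$ is admissible whenever every edge lies in a clique. Theorem 3.1 and Fact 6.1 give the result.

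For Theorem 1.3(1), note that $N=n^{k-1/m+o(1)}$. For small $\delta$, Lemma 5.5 shows that the expected number of poor edges is $o(n^{k-1})$, so Theorem 3.1 applies. Part (2) follows from Fact 6.1.

For larger densities, let $p_0$ be the density at which $D=10k\log n$. Use Lemma 5.3 to split off copies of $G^{(k)}_{\rm div}(n,p_0)$ until the remaining density lies in $[p_0,2p_0]$. There are at most $n$ copies. By Lemma 5.5 and Theorem 3.1, each is decomposable with probability $1-O(n^{-2})$. The remainder is covered by the case already treated. ∎

*Proof of Corollary 1.4.* By Tran's theorem [19], we may assume that $D=O(\log n)$. Use the construction of Lemma 5.3 with $p_2=\xi p$, where $\xi=n^{-1/20}$. Given $G$, the $k$-graph $G_2$ is a binomial subset of density $\xi$, conditioned on $G_2\equiv G$. By Fact 5.1, for almost every $G$, this conditioning changes the joint law of any $(\log n)^{O(1)}$ coordinates by only $n^{-\omega(1)}$.

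For small $\delta$, Lemmas 5.4 and 5.5 show that w.h.p. $G$ is tame and every edge has $d(e)>2\delta D$. Given such a $G$, a poor edge of $G_1$ requires $\Omega(D/\kappa)$ of the $O(\kappa D)$ outer edges of its extensions to lie in $G_2$. This has probability $n^{-\omega(1)}$. Theorem 3.1, with $A=2k+2$, and Markov's inequality now show that w.h.p.
$$\mathbb P(G_1\text{ is decomposable}\mid G)\ge1-n^{-2k-1}.$$

Suppose that such a $G$ has no fractional decomposition. Farkas' lemma gives edge weights $y$ with $\|y\|_\infty=1$ and $y(G)<0$, such that $y(K)\ge0$ for all cliques $K\subseteq G$. Conditionally on $G$, we have $\mathbb E\,y(G_1)\le n^{-\omega(1)}$, while $y(G_1)\ge0$ whenever $G_1$ is decomposable. Since $|y(G_1)|\le n^k$, it follows that $\mathbb E|y(G_1)|=O(n^{-k-1})$, and hence $\mathbb E\,y(G_1)^2=O(1/n)$. However, near-independence of pairs gives $\operatorname{Var}y(G_1)\ge\xi/2$, a contradiction. ∎

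## 7. Concluding remarks

We have not optimised the constant in Theorem 1.3. It would be interesting to show that, above $p^*$, the smallest leave equals the smallest number of edges whose deletion makes $G$ divisible. We have also not treated random regular graphs, where the paths of Section 4 would have to respect the degree constraints.

Lemma 4.1 uses only that packability is preserved by adding cliques, so it may apply to other decomposition problems. It gives no way of finding the new packing. We do not know whether the decompositions in Theorem 1.2 can be found in polynomial time.

## References

1. M. Aizenman and G. Grimmett, *Strict monotonicity for critical points in percolation and ferromagnetic models*, J. Stat. Phys. 63 (1991).
2. N. Alon, J. H. Kim, and J. Spencer, *Nearly perfect matchings in regular simple hypergraphs*, Israel J. Math. 100 (1997).
3. M. Delcourt, T. Kelly, and L. Postle, *Clique decompositions in random graphs via refined absorption*, arXiv:2402.17857.
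4. M. Delcourt and L. Postle, *Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings*, arXiv:2204.08981.
5. M. Delcourt and L. Postle, *Refined absorption: a new proof of the existence conjecture*, arXiv:2402.17855.
6. P. Diaconis and L. Saloff-Coste, *Comparison theorems for reversible Markov chains*, Ann. Appl. Probab. 3 (1993).
7. S. Glock, D. Kühn, A. Lo, and D. Osthus, *The existence of designs via iterative absorption*, Mem. Amer. Math. Soc. 284 (2023).
8. J. E. Graver and W. B. Jurkat, *The module structure of integral designs*, J. Combin. Theory Ser. A 15 (1973).
9. P. E. Haxell, *A note on vertex list colouring*, Combin. Probab. Comput. 10 (2001).
10. S. Janson, T. Łuczak, and A. Ruciński, *Random Graphs*, Wiley, 2000.
11. A. Johansson, J. Kahn, and V. Vu, *Factors in random graphs*, Random Structures Algorithms 33 (2008).
12. F. Joos and Z. Smith, *Fractional clique decompositions in random hypergraphs*, arXiv:2609.29943.
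13. J. Kahn, *Hitting times for Shamir's problem*, Trans. Amer. Math. Soc. 375 (2022).
14. P. Keevash, *The existence of designs*, arXiv:1401.3665.
15. P. Keevash, *A short proof of the existence of designs*, preprint, 2024.
16. J. H. Kim and V. H. Vu, *Concentration of multivariate polynomials and its applications*, Combinatorica 20 (2000).
17. T. P. Kirkman, *On a problem in combinations*, Cambridge and Dublin Math. J. 2 (1847).
18. Mahabaduge and Simkin, preprint on fractional triangle decompositions of random graphs, 2025.
19. T. Tran, *The threshold for fractional clique decompositions of random hypergraphs, via matrix scaling*, arXiv:2610.00924.
20. R. M. Wilson, *The necessary conditions for $t$-designs are sufficient for something*, Utilitas Math. 4 (1973).
21. R. M. Wilson, *An existence theory for pairwise balanced designs, III*, J. Combin. Theory Ser. A 18 (1975).
22. R. Yuster, *Combinatorial and computational aspects of graph packing and graph decomposition*, Comput. Sci. Rev. 1 (2007).
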